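\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\sel}{\mathsf{sel}}
\newcommand{\open}{\mathsf{open}}
\newcommand{\head}{\mathsf{head}}
\newcommand{\tail}{\mathsf{tail}}
\newcommand{\rt}{\mathrm{root}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{A Tight $\Theta(\log\log n)$ Bound on the Price of Stability for Undirected
Shapley Network Design Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a Shapley network design game, each of $n$ players connects two terminals by a path, and the
users of an edge divide its cost evenly. The price of stability compares the cheapest Nash
equilibrium with the cheapest network that connects all the pairs.
We show that on undirected networks its worst-case value is $\Theta(\log\log n)$.
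The upper bound holds for arbitrary terminal pairs, where the best known bound was
$O((\log\log n)^2)$. The lower bound holds even when all players have the same sink.
Only constant lower bounds were known before, with or without a common sink.
\end{abstract}

\section{Introduction}

In a Shapley network design game, $n$ selfish players build a network together. Each chooses a
path between its two terminals and pays an equal share of every edge on that path.
A Nash equilibrium of this game can be far more expensive than an optimal network.
A designer who can recommend paths but cannot enforce them will look for the cheapest
equilibrium. The ratio of its cost to the optimum is the price of stability.

Anshelevich et al.~\cite{ADKTWR} introduced the game and bounded its price of stability by the
harmonic number $H(n)$. This is tight for directed networks, and they left the undirected case open.
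For undirected networks with a single sink, Li~\cite{Li} proved the bound $O(\log n/\log\log n)$.
For broadcast games, where in addition every vertex holds a player, the bounds of Fiat et
al.~\cite{FKLOS} and of Lee and Ligett~\cite{LL} were brought down to a constant by Bil\`o, Flammini
and Moscardelli~\cite{BFM}. Freeman, Haney and Panigrahi~\cite{FHP} extended the constant bound to
single sink games on quasi-bipartite graphs.
For arbitrary terminal pairs, the improvements in \cite{DFKM,MMM} were still of order $\log n$.
The closest work to ours is a recent paper of Mamageishvili~\cite{Mam}, who proved
$O(\log\log n)$ for a single sink and $O((\log\log n)^2)$ for arbitrary pairs.
The best lower bounds, due to Bil\`o et al.~\cite{BCFM}, are $1.862$ for a single sink and
$348/155$ in general. Kawase and Makino~\cite{KM} showed that an equilibrium of minimum potential can
cost $\Omega(\sqrt{\log\log n})$ times the optimum. Their examples are broadcast games, however, and
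so they have cheap equilibria as well.

\medskip
\noindent\textbf{Our results:} We determine the order of the price of stability, both for a single
sink and for arbitrary pairs.

\begin{theorem}\label{thm:upper}
Every undirected Shapley network design game with $n$ players has price of stability
$O(\log\log n)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For all large $n$ there is an undirected Shapley network design game with $n$ players and a single
sink whose price of stability is $\Omega(\log\log n)$.
\end{theorem}

In particular, the constant bound for broadcast games does not extend to all single sink games.
The proof of Theorem~\ref{thm:upper} follows the scheme of \cite{Mam}: compare a potential minimizer
with a random rerouting, and sum over doubly exponential ranges of loads. The new step is a rerouting
along R\"acke's trees~\cite{Rac,AF} with truncated capacities, which hardly disturbs the heavily used
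edges. Theorem~\ref{thm:lower} takes most of the paper.

\section{Preliminaries}
\label{sec:prel}

The network is an undirected graph with edge costs $c_e>0$; edges of cost zero can be contracted.
An \emph{outcome} gives each player $i$ a simple path $P_i$ from $s_i$ to $t_i$. The \emph{load}
$f_e$ is the number of paths through $e$, and player $i$ pays $\sum_{e\in P_i}c_e/f_e$. The cost
$|X|$ of an outcome $X$ is the total cost of the edges it uses, and $OPT$ is an outcome of minimum
cost. An outcome is a \emph{Nash equilibrium} if no player can pay less by changing only its own path.

Let $H(j)=\sum_{i=1}^j 1/i$. Rosenthal's potential~\cite{Ros} is $\Phi=\sum_e c_eH(f_e)$.
When one player moves, $\Phi$ changes by exactly the change in that player's payment. Hence a
minimizer of $\Phi$ is an equilibrium, and it costs at most $\Phi(OPT)\le H(n)|OPT|$.
The next lemma is a standard exchange argument.

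\begin{lemma}\label{lem:tree}
In a Nash equilibrium, two paths with two common vertices coincide between these vertices.
In particular, if there is a single sink, then the paths form a tree.
\end{lemma}

\begin{proof}
Suppose that the two subpaths $A$ and $B$ differ. The first player does not gain by replacing $A$
with $B$ and deleting cycles, so
$\sum_{e\in A\setminus B}c_e/f_e\le\sum_{e\in B\setminus A}c_e/(f_e+1)$.
Adding the same inequality for the second player gives a contradiction.
\end{proof}

We need one result on spanning trees. Consider a connected multigraph on $\nu$ vertices with
capacities $u_e>0$. For an edge $e$ of a spanning tree $\tau$, let $u_\tau(e)$ be the total capacity
of the edges between the two components of $\tau-e$. For $e\notin\tau$, let $u_\tau(e)=0$.
There is a distribution on spanning trees such that
\begin{equation}\label{eq:racke}
\Ex\,u_\tau(e)\le O(\log^2\nu\log\log\nu)\cdot u_e\qquad\text{for every edge }e.
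\end{equation}
This is the stretch bound of Elkin et al.~\cite{EEST} combined with R\"acke's equivalence between
stretch and congestion~\cite{Rac}, in the form given by Andersen and Feige~\cite[Theorem 6]{AF}.

\section{An $O(\log\log n)$ Upper Bound for Arbitrary Terminal Pairs}
\label{sec:upper}

Let $NASH$ be a minimizer of $\Phi$, with loads $f_e$. By Lemma~\ref{lem:tree}, any two of its paths
meet in a subpath or not at all. Suppress every vertex of $NASH$ that is neither a terminal nor an end
of such a subpath. Each suppressed vertex has two edges, with the same users. Likewise suppress the
nonterminal vertices of degree two in the forest $OPT$. Let $\Gamma$ be the multigraph obtained by
gluing the two graphs at the terminals only. It has $O(n^2)$ vertices. Since $H(a+b)\le H(a)+H(b)$,
every outcome in $\Gamma$ yields an outcome of the original game with no larger potential. So every
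outcome in $\Gamma$ has potential at least $\Phi(NASH)$.

Fix an integer $\Lambda=O(\log^3 n)$ that is at least $3$, at least $H(n)$, and at least the factor in
(\ref{eq:racke}) for each component of $\Gamma$. Let $m\ge\Lambda^8$ be an integer. Give the edges of
$OPT$ capacity $m^2$, and give each edge $e$ of $NASH$ capacity $\min\{f_e,m^2\}$. Call an edge
\emph{thick} if its capacity is $m^2$ and \emph{thin} otherwise. In each component, draw a tree $\tau$
as in (\ref{eq:racke}). Every player replaces each thin edge of its path by the path in $\tau$ with the
same ends, and then deletes cycles. Let $f'_e$ be the new loads.

An edge $e$ gains at most $u_\tau(e)$ users. By the concavity of $H$, an edge of $OPT$ has
$\Ex H(f'_e)\le H(\Lambda m^2)$, and an edge of $NASH$ has
\begin{equation}\label{eq:any}
\Ex H(f'_e)-H(f_e)\le\ln\bigl(1+\Lambda\min\{1,m^2/f_e\}\bigr).
\end{equation}
The right side is at most $2\ln\Lambda$. If $f_e>m^4$, it is at most $\Lambda/m^2\le 1/H(n)$.

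Now let $e$ be thin, so that $f'_e\le u_\tau(e)$. We claim that $f'_e=0$ unless $u_\tau(e)\ge m^2$.
This is clear if $e\notin\tau$. If $e\in\tau$ and $u_\tau(e)<m^2$, then no thick edge crosses the cut
defined by $\tau-e$. As the edges of $OPT$ are thick, this cut separates no terminal pair. The new
paths are simple and can cross the cut only through $e$, so none of them uses $e$.
Since $H(x)/x$ is decreasing, the claim shows that an edge of $NASH$ with $f_e\le m$ has
$$
\Ex H(f'_e)\le\frac{H(m^2)}{m^2}\,\Ex\,u_\tau(e)\le\frac{\Lambda H(m^2)}{m}\le\frac12\le\frac{H(f_e)}2 .
$$
The expected change of the potential is nonnegative. Using $|NASH|\le H(n)|OPT|$ for the edges with
$f_e>m^4$, and $H(\Lambda m^2)+1\le4\ln m$, we get
\begin{equation}\label{eq:band}
\frac12\sum_{e:\,1\le f_e\le m}c_eH(f_e)\;\le\;4\ln m\cdot|OPT|+2\ln\Lambda\sum_{e:\,m<f_e\le m^4}c_e .
\end{equation}

Put $m_j=\Lambda^{8\cdot4^j}$. Let $a_0$ be the cost of the edges with $1\le f_e\le m_0$, and for
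$j\ge1$ let $a_j$ be the cost of those with $m_{j-1}<f_e\le m_j$. The latter edges have
$H(f_e)\ge\frac14\ln m_j$, and $\ln m_j\ge32\ln\Lambda$. So (\ref{eq:band}) with $m=m_j$ gives
$$
a_j\le32\,|OPT|+a_{j+1}/2\qquad(j\ge1).
$$
Only $O(\log\log n)$ of the $a_j$ are nonzero, and downward induction gives $a_j\le64\,|OPT|$ for all
$j\ge1$. Then (\ref{eq:band}) with $m=m_0$ gives $a_0\le320\ln\Lambda\cdot|OPT|$. Hence
$|NASH|=\sum_ja_j=O(\log\log n)\,|OPT|$, which proves Theorem~\ref{thm:upper}.

\section{An $\Omega(\log\log n)$ Lower Bound for the Single Sink Case}
\label{sec:lower}

We first build a gadget in which large groups of players can share a cheap line, but each group also
has a slightly shorter route of its own. The routes together cost $\Omega(k)$ times as much as the line.
This alone is not enough, because a large group has no reason to leave the line one player at a time.

We therefore add a \emph{controller}, a set of players who can either stay out of the gadget or pass
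through it. If a group is off its route, these players enter one at a time and load that route until
the group prefers it. Loading an empty route is expensive. The expense is offset by other controller
players, who ride cheaply on the longer path that the group is using. The controller costs far more
than the gadget, but one controller serves any number of copies.

Section~\ref{sec:plan} describes the order in which the edges are loaded, and
Section~\ref{sec:controller} turns this order into a game. Throughout, $k$ is a large integer and $t$
is the sink. We speak of costs as lengths, and regard an edge as an interval that may be subdivided.

\subsection{The gadget}

The gadget is in the spirit of the lower bounds for online Steiner trees~\cite{IW} and for potential
minimizers~\cite{KM}. Let $L=2^{3k+8}$ and take a complete binary tree with $k$ levels. Give the top
node the interval $[0,L]$, and give the children of a node $v$ the two halves of its interval $I_v$.
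Place $v$ at the center of $I_v$ and put $r_v=|I_v|/2$. One end of $I_v$ is the position of the parent
of $v$; for the top node, let the point $L$ play this role. The child of $v$ on that side is
\emph{near} and the other is \emph{far}.

Put $q_v=32$ if $v$ is the top node or a near child, and $q_v=2q_u$ if $v$ is the far child of $u$.
Put $\omega_v=2^{22k}$ for the top node, and $\omega_v=\omega_u/(16q_u)$ if $v$ is a child of $u$.
The nodes with $\omega_v\ge2^{2k}$ are the \emph{groups}, and the other nodes are discarded. Group $v$
holds $w_v=2^{\omega_v}$ players, called \emph{residents}. Let $g_v$ be one more than the number of
residents at the proper descendants of $v$.

The \emph{line} is the path along $[0,L]$ whose vertices are the two ends, the groups, and the
\emph{midpoints} between consecutive ones of these. Each group $v$ also has a \emph{route} $R_v$ made
of three new edges. Write $r=r_v$ and $q=q_v$, and use the coordinate in which $v$ is at $0$ and its
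parent is at $r$. The vertices of $R_v$ are $v$, two new vertices $a_v$ and $b_v$, and a last vertex.
They have coordinates
$$
0,\qquad -r/q,\qquad r/16,\qquad r-4r/q,
$$
and the length of each edge is the distance between the coordinates of its ends. Thus
$|R_v|=r-2r/q$. The last vertex is $a_u$ if $v$ is the far child of $u$, and $b_u$ if $v$ is the near
child of $u$. In both cases the two positions assigned to this vertex agree. Finally, the two ends of
the line and the last vertex of the top route are identified into one vertex, the \emph{hub}.

The \emph{region} $K_v$ consists of the line edges in $I_v$ and the routes of $v$ and its descendants.
It meets the rest of the gadget only in its \emph{boundary}: the ends of $I_v$ and the last vertex of
$R_v$.

\begin{lemma}\label{lem:gadget}
\begin{enumerate}
\item[(a)] All edge lengths are integers of size at least $100$, and those on $R_v$ are multiples of
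$q_v$. Also $q_v\le 2^{k+4}$ and $g_v\le w_v^{1/(8q_v)}$.
\item[(b)] The routes form a tree of total length at least $kL/5$.
\item[(c)] Let $Q$ be a path in $K_v$ from $x\in\{v,a_v,b_v\}$ to a vertex $z$ that is a later one of
these three or an end of $I_v$. Suppose that $Q$ has no edge of $R_v$, and no inner vertex on $R_v$ or
on the boundary. Let $p$ be the length of $R_v$ from $x$ to $z$ in the first case, and from $x$ to its
last vertex in the second. Then $|Q|\ge(1+1/q_v)p+100$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The numbers $q_v\le2^{k+4}$ and $r_v\ge2^{2k+8}$ are powers of two, which gives the claims on
lengths. Moreover $g_v\le2^k\,2^{\omega_v/(16q_v)}$ and $\omega_v/(16q_v)\ge k$.

(b) Each route hangs from the route of its parent, so the routes form a tree. We have
$\log_2(16q_u)=9+j_u$, where $j_u$ is the number of consecutive far steps that end at $u$. On a random
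descending path each $j_u$ has mean at most $1$. So for a random node $v$ of a given level,
$\log_2(2^{22k}/\omega_v)$ has mean at most $10k$. By Markov's inequality, at least half of the nodes
of each level are groups. Since $|R_v|\ge\frac{15}{16}r_v$, their routes have total length at least
$L/5$.

(c) The path $Q$ stays on the far side or on the near side of $v$. If $z$ is an end of $I_v$, then the
coordinates of $(x,z)$ are $(0,\pm r)$, $(-r/q,-r)$ or $(r/16,r)$. In each case $|Q|$ is at least the
distance between the coordinates, and this is at least $p+2r/q$. Otherwise $x=v$ and $p\le r/8$. Then
$Q$ contains the last edge of the route of a child of $v$, whose length is at least
$13r/32\ge p+2r/q$. The claim follows from $p\le r$ and $r/q\ge100$.
\end{proof}

Let $m=2^{2^{22k}}$ be the size of the top group. A \emph{copy} consists of $m$ gadgets with a common
hub, which is joined to $t$ by a \emph{stem} of length $\sigma=mL$. It has $F$ residents, where
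$m^2\le F\le2m^2$. Put
$$
Z=m^3,\qquad D=5L,\qquad\eta=2^{-2^k},\qquad T_d=Z^{30(D+1-d)}\quad(0\le d\le D).
$$
Both $D$ and $H(T_0)$ are $2^{O(k)}$. So for large $k$ and every group $v$,
\begin{equation}\label{eq:par}
w_v^{-1/2}\le\eta\le\min\Bigl\{\frac1{H(T_0)},\frac1{8q_vD}\Bigr\},\qquad
\sigma\ge10H(T_0),\qquad F+\sigma+DH(T_0)\le\frac Z{10}.
\end{equation}

\subsection{The plan}
\label{sec:plan}

In this subsection we consider one copy. A \emph{routing} gives a path to the hub to each resident,
and possibly to one more player, the \emph{scout}, who starts at a midpoint. Let $y_e$ be the load of a
gadget edge $e$ in the routing. Let $y^*_e$ be its load when the scout is absent and the residents use
only the tree of routes. We say that $e$ has an \emph{excess} if $y_e>y^*_e$.

A \emph{plan} is a rooted tree whose nodes other than the root are called \emph{blocks}. Blocks of odd
depth are \emph{sensors} and blocks of even depth are \emph{builders}. They carry the following data.
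\begin{itemize}
\item A block $X$ has a \emph{segment}: an interval of length $\ell(X)$ inside one gadget edge, running
from a \emph{base} to a \emph{tip}. Let $U(X)$ be the union of the hub and the segments of $X$ and its
ancestors, and let $U(\rt)$ be the hub. The points of $U(X)$ are \emph{covered} at $X$. The base must be
the only point of the segment that is covered at the parent of $X$, so $U(X)$ is a tree.
\item A block $X$ has integers $\lambda(X),\lambda'(X)\in[0,F+1]$. Its \emph{load} in a routing is the
load of the edge that contains its segment. It is \emph{on} if this load is at least $\lambda(X)$, and
\emph{off} otherwise. We put $\En(X)=\ell(X)\,|H(\lambda(X))-H(\lambda'(X))|$.
\item A builder has a \emph{witness}, which is either the builder itself or its parent.
\end{itemize}
A builder may be \emph{trivial}: its segment is just the hub, and its load, $\lambda$ and $\lambda'$ are
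all $0$. A routing \emph{fits} a node $X$ if the union of its paths with $U(X)$ is a tree. A path that
reaches a covered point then follows $U(X)$ to the hub.

\begin{lemma}\label{lem:plan}
There is a plan of depth at most $D$, in which every node has at most $Z$ children and every sensor
has at least one, with the following properties. Here $S$ is any sensor, $A$ is its parent and $B$ is
any child of $S$.
\begin{enumerate}
\item[(P1)] Every nontrivial block $X$ has $1/Z\le\ell(X)\le1$. A path that leaves its segment at the
tip travels at least $10$ before it reaches a point covered at the parent of $X$.
\item[(P2)] $\En(S)\ge\En(B)+2/Z$. In a routing that fits $A$, the load of $B$ is at most
$\lambda'(B)$, and if $S$ is off then its load is at most $\lambda'(S)<\lambda(S)$. Also
$\lambda(B)\le\lambda'(B)$.
\item[(P3)] Either the base of $B$ lies in $U(A)$, or $B$ is \emph{stacked}: its segment continues that
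of $S$ in the same edge, $\ell(B)=\eta$, $\lambda(B)\ge\lambda(S)$, and $B$ is its own witness.
\item[(P4)] In a routing that fits a node $X$, some child of $X$ is on in each of these cases:
(i) $X$ is the root and the scout is present; (ii) $X$ is a sensor; (iii) $X$ is a builder whose witness
is on, and the scout is not the only user of an uncovered interval of length greater than $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut the edges of each route $R_v$ into \emph{cells} of length $q_v/(q_v+1)$. Routes will be covered
backwards, from the last vertex. The \emph{next cell} of $R_v$ is the uncovered part of the first cell
in this order that is not entirely covered. Each sensor, together with its children, \emph{serves} a
group $v$. Every nontrivial builder that serves $v$ has $\lambda'=w_v+g_v$. Each node of even depth is
either a \emph{regular node} or a \emph{detour node}.

The root is regular, and its \emph{candidates} are the $m$ top groups. The candidate of a regular
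builder that serves $v$ is $v$ itself if $R_v$ is not entirely covered. Otherwise its candidates are the
children of $v$ that are groups. The construction will maintain the following invariant. At a regular
node with candidate $v$, the covered set consists of the routes of the proper ancestors of $v$, a final
part of $R_v$, and \emph{stubs}, which are end pieces of edges and have length at most $\eta D$.
In particular, the boundary of $K_v$ is covered.

A \emph{frontier edge} of $v$ is an edge of $K_v$ that has a covered end but is not entirely covered.
These are the edge $e$ that contains the next cell of $R_v$, the two outer line edges of $I_v$, and the
last edges of the children's routes if they end at covered vertices. Each has only one covered end.
For each candidate $v$, a regular node has the following children.
\begin{enumerate}
\item[(a)] A sensor on the next cell of $R_v$, with $(\lambda,\lambda')=(y^*_e+1,y^*_e)$. Its only
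child is a trivial builder, which is regular.
\item[(b)] For each frontier edge $e'\ne e$, a sensor that lengthens the (possibly empty) stub on $e'$
by $\eta$, with $(\lambda,\lambda')=(y^*_{e'}+1,y^*_{e'})$. All its children have $\lambda=w_v$. One is
a regular builder on the next cell of $R_v$. In addition, for each frontier edge $e''\ne e$ there is a
builder that lengthens the stub on $e''$ by $\eta$. This builder is a detour node, and its
\emph{detour} is the resulting stub.
\end{enumerate}
A detour node that serves $v$ has the following children, which also serve $v$.
\begin{enumerate}
\item[(c)] For each way of extending the detour inside $K_v$ to the next point at integer distance from
the ends of its edge, a sensor on this extension, with $(\lambda,\lambda')=(w_v,g_v)$. Its only child
is a builder on the next cell of $R_v$, with $\lambda=0$. This builder is a detour node with the
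extended detour. We include the pair only if the next cell exists, the extension does not touch $R_v$,
each of the two segments meets the earlier covered set only in its base, and both satisfy the distance
condition in (P1).
\end{enumerate}
A builder on a stub is its own witness. The witness of every other builder is its parent.

On a path from the root, every pair of a sensor and a builder covers a new cell, with at most one
exception. These cells lie on the routes of a descending chain of groups, whose total length is at
most $L$. So the depth is at most $2(2L+1)\le D$, and the invariant holds. Property (P3) is immediate:
the stacked builders are those with $e''=e'$. Property (P1) holds for (a) and (b) because edges have
length at least $100$, while every partly covered edge other than $e$ carries only a stub. It holds for
(c) by definition.

\emph{Proof of (P2).} The boundary of $K_v$ is covered, so only group $v$, its descendants and the
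scout use edges of $K_v$. Hence an edge of $K_v$ has load between $w_v$ and $w_v+g_v$ if group $v$ uses
it, and at most $g_v$ otherwise. This gives the claims on loads. For the inequality we omit the
subscript $v$ and use Lemma~\ref{lem:gadget}(a) and (\ref{eq:par}). In (a), $\En(S)\ge1/(2F+2)$ and
$\En(B)=0$. In (b), $\En(S)\ge\eta/g\ge w^{-0.6}$ and $\En(B)\le g/w\le w^{-0.9}$. In (c),
$\ell(S)\ge1-\eta D\ge1-1/(8q)$, so
$$
\En(S)-\En(B)\ge\Bigl(1-\frac1{4q}\Bigr)\ln w-1-\frac q{q+1}(\ln w+2)\ge\frac{\ln w}{2q}-3\ge1 .
$$

\emph{Proof of (P4).} A regular node has a child that is on whenever a frontier edge of one of its
candidates has an excess. In case (i), $F+1$ players reach the hub, so some edge at the hub has an
excess. In case (ii), the child of a sensor of type (a) or (c) is always on. For a sensor of type (b),
group $v$ reaches the covered set through a frontier edge, and the child on that edge is on.

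Consider case (iii) for a regular builder $X$ that serves $v$. We first find an edge of $K_v$ with an
excess that has a covered end and is not entirely covered. The edge of the witness will do, unless the
witness is of type (a) and has just completed its edge $e$. In that case let $z$ be its tip. The load
of $e$ is the number of residents at $z$ plus the loads of the other edges at $z$, both for $y$ and for
$y^*$. So one of those edges has an excess. The edge that we have found is a frontier edge of a
candidate of $X$, unless $R_v$ is entirely covered and the edge lies in a half of $I_v$ with no group
in its interior. No resident uses such an edge, so the scout would be its only user. This is excluded.

It remains to consider a detour node $X$. Let $z$ be the vertex where its detour starts, and let $i$ be
the number of sensors of type (c) above $X$. The witness is the last segment of the detour. It is on,
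so group $v$ uses it. The path of this group therefore first meets $U(X)$ at the tip of the detour, and
follows the detour to $z$. Let $x$ be the last vertex of $R_v$ on this path before the tip, and let $Q$
be the subpath from $x$ to $z$. Since $x$ is uncovered, $R_v$ has a next cell, and
Lemma~\ref{lem:gadget}(c) applies to $Q$. The $i$ cells covered since the detour began give
$p\ge iq_v/(q_v+1)$, so $|Q|\ge i+100$.

Now extend the detour along $Q$. Its length becomes $i+1$, so its new tip is at least $99$ away from
$x$ along $Q$. Thus the extension does not touch $R_v$, and both new segments meet the earlier covered
set only in their bases. Apart from stubs, the only partly covered edges are the current edges of the
detour and of $R_v$. A path that violates (P1) would have to pass from one of them to the other through
a common end. This end can only be $x$, which is too far away. So the pair is included in the plan,
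and its sensor is on because group $v$ uses it.
\end{proof}

\subsection{The controller}
\label{sec:controller}

\paragraph{Players and lists.}
A node $X$ of depth $d$ in the plan has $T=T_X:=T_d$ players $X_1,\dots,X_T$, its \emph{members}. Each
block $X$ also has four \emph{helpers} $\open(X)$, $\head(X)$, $\tail(X)$ and $\sel(X)$, and the root
has one helper $\sel(\rt)$. Let $N$ be the total number of members and helpers. These players and one
scout form the controller.

Members and helpers are arranged in lists, which will force them to act in order. Each is in exactly
one \emph{home list}. The home list of the root consists of its members followed by $\sel(\rt)$. A block
$X$ has two home lists,
$$
(\head(X),X_1,\dots,X_T,\tail(X))\qquad\text{and}\qquad(\open(X),\sel(X)).
$$
For each sensor $S$ with parent $A$, and each child $B$ of $S$, there are the \emph{gate lists}
$$
\begin{array}{ll}
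\text{entry of }S: & (\sel(A),\ \open(S),\ \head(S)),\\
\text{entry of }B: & (\sel(S),\ \head(B)),\\
\text{exit of }B: & (\tail(B),\ \tail(S),\ \open(B)).
\end{array}
$$
Along a path from the root of the plan, all lists agree with the following \emph{standard order}. It
begins with the home list of the root, and continues for each successive sensor $S$ and builder $B$ with
$$
\open(S),\head(S),S_1,\dots,S_{T_S},\ \sel(S),\head(B),B_1,\dots,B_{T_B},\ \tail(B),\tail(S),\open(B),\sel(B).
$$
Give each list a \emph{level} in $\{1,\dots,3D+1\}$, strictly decreasing along such a path in this order:
the home list of the root, and then for each $S$ and $B$ the entry of $S$, both home lists of $S$, the
entry of $B$, the long home list of $B$, the exit of $B$, and the short home list of $B$.
Inspection of the lists shows:
\begin{equation}\label{eq:lists}
\parbox{0.85\textwidth}{If a player is in a home list and a gate list, then it is last in the one of
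higher level or first in the one of lower level.}
\end{equation}

\paragraph{Options and budgets.}
An \emph{option} lets a player enter any copy at a given point, its \emph{port}. Each option has a
\emph{budget} $\theta$. The scout has an option at every midpoint, with $\theta=1$. The $j$th member of
the root has an option at the hub, with $\theta=\sigma/(F+j+\frac12)$; this cascade is modeled on the
$H(n)$ example in \cite{ADKTWR}.

A member of a block has one option, and a helper has one option for each gate list that contains it.
Each of these options \emph{probes} a block $X$ and has its port on the segment of $X$. The table gives
the distance of the port from the base, a reference price $\pi(y)$ and a margin $\mu$. Here $T=T_X$ and
$\delta=\ell(X)/T$.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|c|c|c}
\text{option} & \text{port} & \pi(y) & \mu\\ \hline
\text{member }X_j & j\delta & \sum_{h=1}^{j}\delta/(y+h) & Z^{-6}/T\\
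i\text{th in the entry of }X & Z^{-10}\delta & Z^{-10}\delta/(y+i) & Z^{-16}/T\\
i\text{th in the exit of a builder with witness }X & T\delta & \sum_{h=1}^{T}\delta/(y+i+h) & Z^{-6}/T
\end{array}
$$
The budget is $\theta=\pi(\lambda(X))+\mu$. It is at most $(\ell(X)H(T)+1)/T$. All budgets are at
most $1$.

\paragraph{The network.}
Take $M$ copies, subdivided at all ports; we choose $M$ at the end. Add the following edges.
\begin{itemize}
\item For each sensor $S$, a \emph{link edge} from $t$ to a new vertex, which holds $\Delta=Z^{10}N$
dummy players. Its cost is $\kappa_S\Delta^2$, where
$\kappa_S=(\En(S)-1/Z)/(T_ST_B)\le1$ and $B$ is any child of $S$.
\item For each home list, a pendant \emph{home edge}. For the root it is attached to $t$. For a sensor
$S$ and its children it is attached to the new vertex of the link edge of $S$.
\item For each gate list and each copy, a pendant \emph{gate edge} attached to the port of the list.
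\end{itemize}
The home edge or gate edges of a list of level $h$ have cost $N^{4h}$. Let $C$ be the total cost of all
home and link edges and of one copy with its gate edges. Put $J=4C(F+\Delta+N+1)$. Neither $C$ nor $J$
depends on $M$.

Each controller player has a new vertex as its source. An edge of cost $J$ joins it to the free end of
the player's home edge, or to $t$ in the case of the scout. For each option and each copy, an edge of
cost $J+\alpha-\gamma-\theta$ joins the source to the port, or to the free end of the gate edge in the
case of a helper. We say that the player is \emph{home} if it uses the first kind of edge and
\emph{out} otherwise. The number $\alpha$ is what the player would pay on its home and link edges if
the members and helpers that are out were exactly those before it in the standard order; for the scout,
$\alpha=0$. The number $\gamma$ is $1/i$ times the cost of the gate edge if the player is $i$th in the
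gate list, and $0$ if there is no gate edge. Note that $|\alpha-\gamma-\theta|\le2C$.

\subsection{The equilibria}

Fix a Nash equilibrium. By Lemma~\ref{lem:tree}, its paths form a tree.

No path passes through the source of another controller player. Otherwise, take such a source farthest
from $t$ in the tree, and an edge by which players arrive there. They come from a single copy or a
single tree of home and link edges, so there are at most $F+\Delta+N+1$ of them. Each pays more than
$C$ for this edge, and could instead reach $t$ for at most $C$.

The \emph{price} $p$ of an option is what the player pays from the port to $t$. Its \emph{advantage} is
the player's payment at home minus its payment with this option, the other players being fixed. By the
choice of the edge costs,
$$
\text{advantage}=\theta-p+\text{home term}+\text{gate term}+\text{link term}.
$$
The home and link terms are the amounts by which the player's shares of its home and link edges exceed
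those counted in $\alpha$. The gate term is $\gamma$ minus its share of the gate edge. An option in use
has advantage at least $0$, and a player who is home has no option with positive advantage.
The load of a link edge lies between $\Delta$ and $\Delta+N$. Therefore
\begin{equation}\label{eq:link}
\parbox{0.85\textwidth}{each player who leaves the link edge of $S$ raises the share of that edge by an
amount between $(1-Z^{-9})\kappa_S$ and $\kappa_S$.}
\end{equation}

\begin{lemma}\label{lem:prefix}
The players of a home list who are out form a prefix of it. The users of a gate edge form a prefix of
its list.
\end{lemma}

\begin{proof}
Suppose this fails for a list of level $h$. Let $a$ be its last player who is out, or who uses the gate
edge in question. Some predecessor of $a$ is missing, so the term of this list in the advantage of $a$
is at most $-N^{4h}/(2N^2)$. Since $a$ is not first in the list, (\ref{eq:lists}) shows that the other
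list of its option, if there is one, either has lower level or has $a$ as its last player. The term of
that list is at most $N^{4h-4}$ in the first case and at most $0$ in the second. The remaining terms
add up to at most $N+1$. So the advantage is negative, a contradiction.
\end{proof}

Call an option \emph{free} if, in its home list and on its gate edge, exactly the predecessors of the
player are out or present, respectively, not counting the player itself. The home and gate terms of a
free option are zero.

The members of the root who are out all use the same copy. Indeed, if two of them used different stems,
the one whose stem has the smaller or equal load would gain by joining the other. We call this copy
\emph{active}.

For the next two lemmas, assume that all members of the root are out. Loads of blocks, and the words
on and off, refer to the routing formed by the residents of the active copy and the scout, if it is
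there. A block is \emph{full} if all its members are out. The root is \emph{selected}, and so is a block
$X$ whose entry is used by the helper $\sel$ of its parent. By Lemma~\ref{lem:prefix}, the selected
nodes form a path from the root, and only their members and helpers can be out. Moreover, if $B$ is a
builder and $\sel(B)$ is out, then so is every player before it in the standard order.

A block $X$ is \emph{grounded} if its parent is selected and the path in $U(X)$ from its base to the hub
uses only segments of full blocks. By (P3), every selected block is grounded, except for a stacked
builder whose parent is not full. Such a builder is the last selected block. A player with its port on a
segment \emph{goes down} if it leaves the segment through the base, and \emph{goes up} otherwise.

\begin{lemma}\label{lem:down}
Let $X$ be a block and $T=T_X$.
\begin{enumerate}
\item[(a)] If $X$ is grounded, then any player can travel from its base in the active copy to $t$ for at
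most $Z^{-29}/T$.
\item[(b)] Let $X$ be selected. A player who probes $X$ outside the active copy has price at least
$5H(T_0)/T$. One who goes up in the active copy pays at least $10/(j+Z^{-20}T)\ge5/T$ beyond the tip,
where $j$ is the number of members of $X$ who go up there.
\item[(c)] Let $X$ be selected and grounded. Its members who are out are in the active copy and go down.
The users of its entry in the active copy also go down.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the depth $d$ of $X$.

(a) By (c), the segment of a full block $X'$ on the way to the hub costs a traveler at most
$H(T_{X'})/T_{X'}$, and the stem costs at most $\sigma/T_0$. The total is at most
$(DH(T_0)+\sigma)/T_{d-1}\le Z^{-29}/T$.

(b) By (c), the members of the ancestors of $X$ stay in the active copy, on the stem and the segments
of these ancestors. Apart from them and the members of $X$, a copy has at most
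$F+4D+2+2Z^{-30}T\le Z^{-20}T$ users. So any other stem has load at most $2T$, which gives the first
claim. The second follows from (P1).

(c) A user of the entry can go down for at most $(Z^{-10}+Z^{-29})/T$, so by (b) it does not go up.
Suppose that $X_s$ is the first member that violates the claim. By going down in the active copy it
would have price at most
\begin{equation}\label{eq:alt}
\delta H(s)+Z^{-29}/T\le\delta(\ln T+1)+Z^{-29}/T .
\end{equation}
By (b) it is therefore in the active copy, and so it goes up.

Nobody reaches the port of $X_s$ from below, because the paths from the base, from the users of the
entry and from the earlier members all lead down. So the $i$th piece of length $\delta$ above this port
has load at most $i$. There are at least $j-1$ such pieces in the segment. Hence the price of $X_s$ is at
least $\delta\ln j+10/(j+Z^{-20}T)$. To see that this exceeds (\ref{eq:alt}), it suffices to check that
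$$
\frac{10}{j+Z^{-20}T}>\frac{\ln(T/j)+2}{T}.
$$
If $j\ge Z^{-20}T$, the left side is at least $5/j$ and the right side is at most $2/j$. Otherwise the
left side is at least $5Z^{20}/T$, while $\ln T\le Z$. So $X_s$ has a better path, a contradiction.
\end{proof}

In particular, if a selected block and all the blocks above it are full, then their segments belong to
the equilibrium tree, and the routing of the active copy fits this block.

\begin{lemma}\label{lem:test}
Consider an option that probes a block $X$ of load $y$.
\begin{enumerate}
\item[(a)] Suppose that the option is free in the active copy and that $X$ is grounded and on. If it is
an exit option, suppose also that $X$ is full. Then it can be used at a price $p<\theta$.
\item[(b)] Suppose that the option is in use, and that no later player in the standard order uses the
segment of $X$ in the active copy. If its player is in the active copy and goes down, then
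$p\ge\pi(y)-\mu$. Otherwise $p>\theta$. Moreover, $p\le\theta$ implies that $X$ is on.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:down}(c), the earlier players counted in $\pi$ go down; in an exit they follow
$X_T$. So going down has price at most $\pi(y)+Z^{-29}/T<\pi(\lambda(X))+\mu$.

(b) We first use Lemma~\ref{lem:down}(b). Outside the active copy, $p\ge5H(T_0)/T>\theta$. Suppose that
the player goes up. If it uses an entry, or if $X$ is stacked, then $\theta\le2/T<p$ by (\ref{eq:par}).
In all other cases $X$ is grounded, so no member goes up and $p\ge10Z^{20}/T>\theta$.

Now suppose that the player goes down in the active copy. The earlier players who probe other blocks
do not use the segment of $X$, by Lemma~\ref{lem:down}(c) and (P3). So the loads on the segment are at
most those in the definition of $\pi(y)$. The only exception is that, for a member or an exit option,
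the users of the entry may share the lowest $Z^{-10}\delta\le\mu$ of the segment. Hence
$p\ge\pi(y)-\mu$. If $X$ is off, then $y<\lambda(X)\le F+1$ and $\delta\ge1/(ZT)$. The first term of
$\pi$ alone then gives $\pi(y)-\pi(\lambda(X))\ge Z^3\mu$, and so $p>\theta$.
\end{proof}

We can now show that the controller cannot come to rest anywhere inside the plan.

\begin{lemma}\label{lem:home}
The player $\sel(\rt)$ is home.
\end{lemma}

\begin{proof}
Suppose not. Then all members of the root are out. Let $S$ be the last selected sensor, $A$ its parent,
and $B$ its selected child if it has one. Consider the sequences
\begin{align*}
\mathcal S&=(\sel(A),\open(S),\head(S),S_1,\dots,S_{T_S}),\\
\mathcal B&=(\sel(S),\head(B),B_1,\dots,B_{T_B},\tail(B),\tail(S),\open(B)).
\end{align*}
By Lemma~\ref{lem:prefix}, the players who are out form a nonempty prefix of $\mathcal S$ and a possibly
empty prefix of $\mathcal B$. Let $s$ and $b$ be the last players of these prefixes. The link terms of
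$s$ and its successor in $\mathcal S$ are nonnegative, and they are zero if $b$ does not exist. The link
terms of $b$ and its successor in the standard order are nonpositive, and they are zero if $S$ is full.
We first prove two claims.

\emph{Claim 1. If $b$ exists, then it is in the active copy and the block that it probes is on.}
Its option is free, since $\sel(B)$ is home. So its price is at most its budget, and
Lemma~\ref{lem:test}(b) applies.

\emph{Claim 2. If $S$ is off and $\tail(S)$ is home, then fewer than $Z^5$ members of $S$ are out.}
We first check that no player of $\mathcal B$ uses the segment of $S$ in the active copy. If $B$ were
stacked, it would be off by (P3), and $b$ would probe it, contrary to Claim~1. So the base of $B$ is in
$U(A)$, and the players who probe $B$ avoid the segment of $S$ by Lemma~\ref{lem:down}(c). By Claim~1,
no user of the exit of $B$ probes $S$.

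Now suppose that $s=S_j$ with $j\ge Z^5$. Its option is free. By (P2) and Lemmas~\ref{lem:down}(c)
and~\ref{lem:test}(b), its price is at least $\pi(\lambda')-\mu$, where $\lambda,\lambda'$ are those of
$S$. We have
$$
\pi(\lambda')-\pi(\lambda)=\delta\bigl(H(\lambda)-H(\lambda')-H(\lambda+j)+H(\lambda'+j)\bigr)
\ge(\En(S)-Z^{-4})/T_S .
$$
At most $T_B+3$ players of $\mathcal B$ are out, so by (\ref{eq:link}) the link term is at most
$\kappa_S(T_B+3)$. Hence $T_S$ times the advantage of $s$ is at most
$$
2Z^{-6}-\En(S)+Z^{-4}+(\En(S)-1/Z)(1+3/T_B).
$$
This is negative because $\En(S)\le Z$ and $T_B\ge Z^{30}$. The contradiction proves Claim~2.

\emph{Case 1: $S$ is full.} We find a player who is home and has an option to which
Lemma~\ref{lem:test}(a) applies. Its link term is zero, so its advantage is positive, which is a
contradiction.
\begin{itemize}
\item If $b$ does not exist, then some child of $S$ is on by (P4), and we take $\sel(S)$.
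\item If $b=B_{T_B}$, then $B$ is on by Claim~1 and $S$ is on by Claim~2. So the witness of $B$ is on,
and we take $\tail(B)$.
\item If $b=\open(B)$, then the witness is on by Claim~1, and the routing fits $B$. All members and
helpers in the active copy stay on $U(B)$ and the stem. The price of the scout, if it is there, is at
most $1$, so it is not alone on an uncovered interval of length greater than $1$. By (P4) some child of
$B$ is on, and we take $\sel(B)$.
\item In all other cases the successor of $b$ in $\mathcal B$ probes the same block as $b$. By Claim~1
we can take this successor.
\end{itemize}

\emph{Case 2: $S$ is not full.} Then $\tail(S)$ is home. If $S$ is on and $\head(S)$ is out, then the
next member of $S$ has positive advantage by Lemma~\ref{lem:test}(a). So $S$ is off or $\head(S)$ is
home. In either case fewer than $Z^5$ members of $S$ are out, by Claim~2 or Lemma~\ref{lem:prefix}.

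Suppose that $b$ exists. If it probes $B$, then (P2) and Lemma~\ref{lem:test}(b) give
$$
\theta-p\le\pi(\lambda(B))-\pi(\lambda'(B))+2\mu\le(\En(B)+2Z^{-6})/T_B .
$$
If it probes $S$, the same upper bound holds because $\theta\le Z/T_S=Z^{-29}/T_B$. More than $T_S-Z^5$
of the players before $b$ are home. By (\ref{eq:link}), $T_B$ times the advantage of $b$ is at most
$$
\En(B)+2Z^{-6}-(\En(S)-1/Z)(1-Z^{-9})(1-Z^5/T_S).
$$
This is negative because $\En(B)+2/Z\le\En(S)\le Z$. Hence $b$ does not exist.

Now the option of $s$ is free and has link term zero, so its price is at most its budget. By
Lemma~\ref{lem:test}(b), $s$ is in the active copy and $S$ is on. By Lemma~\ref{lem:test}(a), the
successor of $s$ in $\mathcal S$ has positive advantage. This is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:routes}
In every Nash equilibrium, no resident uses a line edge.
\end{lemma}

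\begin{proof}
By Lemmas~\ref{lem:prefix} and~\ref{lem:home}, the only controller players who can be out are the scout
and the first $j$ members of the root, for some $j$. Suppose that $j\ge1$. The price of the $j$th member
is at most $\sigma/(F+j+\frac12)$, so the scout is in the active copy. If $j<T_0$, then the next member
has positive advantage. If $j=T_0$, then $\sel(\rt)$ has positive advantage by (P4) and
Lemma~\ref{lem:test}(a). So $j=0$. The scout is home too, since otherwise the first member of the root
would gain by joining it.

Suppose that a resident uses a line edge. Then its whole group passes through a midpoint. A gadget has
total length at most $(k+1)L$, so the scout could follow this group at a price of at most
$(k+1)L\,2^{-2^{2k}}+\sigma/F<1$. This is below its budget, a contradiction.
\end{proof}

\subsection{The price of stability}

By Lemma~\ref{lem:routes}, every equilibrium uses all the routes of all $Mm$ gadgets. By
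Lemma~\ref{lem:gadget}(b), it costs at least $MmkL/5$.

Choose $M=\lceil(N+2)J\rceil$. Keeping all controller players home and sending the dummy players over
their link edges costs at most $(N+1)J+C\le M$. The lines and stems connect all residents at a cost of
$2MmL$. Hence $|OPT|\le3MmL$, and the price of stability is at least $k/15$.

Finally, the plan has $Z^{O(D)}$ nodes, so $N=Z^{O(D)}$. The numbers $C$, $J$ and $M$ are $N^{O(D)}$, so
the game has $n_k=Z^{O(D^2)}$ players. As $D$ and $\log Z$ are $2^{O(k)}$, we have $\log\log n_k=O(k)$.
For a given large $n$, take the largest $k$ with $n_k\le n$, and place the remaining $n-n_k$ players at
$t$. The resulting game has price of stability $\Omega(\log\log n)$, which proves
Theorem~\ref{thm:lower}.

\end{document}
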